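\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{mydef}[theo]{Definition}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{rmk}[theo]{Remark}
\newtheorem{hypo}[theo]{Hypothesis}
\numberwithin{equation}{section}

\newcommand{\SE}{{\bf SE}(2)}
\newcommand{\ep}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bc}{{\bf c}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\proof}{\noindent{\bf Proof}\hspace{0.2in}}
\newcommand{\qed}{\hfill\rule{.07in}{.1in}\vspace{1ex}}
\newcommand{\step}[1]{\medskip\noindent{\em #1}}

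\title{Center bundle reduction for Archimedean spiral waves with weak lattice perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Much of what is known about the meandering, drift and phase-locking of spiral waves comes from ordinary differential equations on the Euclidean group. The center manifold theorem which derives these equations from a reaction-diffusion system requires a spectral gap, and Archimedean spirals do not have one. In this paper we prove the reduction without that hypothesis. We consider a rotating or meandering spiral on the whole plane which emits diffusively stable wave trains with outward group velocity, and we assume nothing about the spectrum of its core. For all small homogeneous or lattice-periodic perturbations of the kinetics, we construct a smooth, finite-dimensional, exponentially attracting invariant manifold, on which the center bundle equations hold exactly and without any limit on time. The main step is to show that the far field survives an arbitrary slow motion of the core. This follows from a Harnack inequality for the phase of a wave train, valid although the system has no maximum principle.
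\end{abstract}

\section{Introduction}

Spiral waves organize the dynamics of many excitable and oscillatory media, from the Belousov--Zhabotinsky reaction to cardiac tissue. They are modelled by reaction-diffusion systems
\begin{equation}\label{rd}
u_t=D\Delta u+f(u,x,\ep),\qquad x\in\R^2,\quad u\in\R^N,
\end{equation}
where $\ep$ is a vector of small parameters and $f(u,x,0)=f_0(u)$. When $\ep=0$, the system is equivariant under the group $\SE$ of planar translations and rotations.

Barkley \cite{B94} explained the meandering of spirals by a low-dimensional ordinary differential equation with this symmetry. Sandstede, Scheel and Wulff \cite{SSW1,SSW2} obtained such {\em center bundle equations} from a center manifold theorem. The equations have since been used to study bifurcations \cite{FSSW,GLM} and forced symmetry-breaking \cite{CL,LW}. In particular, Kitanov and LeBlanc \cite{KL} deduced from them that a weak lattice can anchor and phase-lock a meandering spiral.

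\subsection{The spectral gap}

The theorem of \cite{SSW1,SSW2} requires the critical spectrum to be isolated. The spirals seen in experiments are Archimedean: far from the core they resemble periodic wave trains, and their essential spectrum reaches the imaginary axis \cite{SS,Scheel}. As is pointed out in \cite[\S8]{KL}, the center bundle equations describe these spirals well, but the theorem does not apply to them.

Sandstede and Scheel \cite{SS} showed that a gap opens in spaces which allow slow exponential growth, and that rigidly rotating spirals are robust under changes of parameters. However, the nonlinearity is not differentiable on those spaces. There is also a physical obstacle. A moving core emits Doppler-shifted waves \cite{SS01}. The phase of the far field then departs from that of the original spiral by an unbounded amount, and the modulations may steepen into shocks. Any reduction valid for all time must show that this process never destroys the wave trains.

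The closest nonlinear results concern one space dimension. Beck, Nguyen, Sandstede and Zumbrun \cite{BNSZ} proved the stability of sources under localized perturbations. De Rijk \cite{dR} and Alexopoulos and de Rijk \cite{AdR} proved the stability of wave trains under bounded perturbations and bounded phase modulations. Modulation equations were justified on long finite time intervals in \cite{DSSS}. In the plane, the motion of perturbed spirals has been computed formally by means of response functions \cite{BH,Dierckx}.

\subsection{Results and methods}

Our main result, Theorem \ref{main}, is a center manifold theorem for rotating and meandering Archimedean spirals. To our knowledge it is the first. Its only spectral hypothesis concerns the emitted wave train, and it can be verified for the Ginzburg--Landau spirals. Theorem \ref{lock} then expresses the averaged center bundle equations in terms of (\ref{rd}), a question raised in \cite{Boily} and \cite[Remark 2.4]{KL}, and proves phase-locking of meandering Archimedean spirals.

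Near the core we combine a weighted norm with an unweighted bound, an idea which goes back to Pego and Weinstein \cite{PW}. The unweighted bound, Theorem \ref{far}, is the heart of the paper. We prove it by treating the phase like a viscosity solution of a Hamilton--Jacobi equation. We borrow the doubling of variables \cite{CIL}, the concave modulus of Ishii and Lions \cite{IL}, and the compactness method of Avellaneda and Lin \cite{AL}. The missing maximum principle is replaced by a Harnack inequality, used in the manner of Savin \cite{Savin} and De Silva \cite{DS}. One step of its proof is modelled on Wang's inequality for heat semigroups \cite{Wang}.

\subsection{Outline of the paper}

Section 2 gives the hypotheses and the main theorem. Section 3 introduces the wave trains of the perturbed medium and the phase. The Harnack inequality is proved in section 4 and is applied to the far field in section 5. We construct the invariant manifold in section 6, treat phase-locking in section 7, and discuss the limits of the results in section 8. Three linear or perturbative propositions are proved in Appendix A.

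\section{Preliminaries}

The matrix $D$ is diagonal and positive. The function $f$ is smooth, and periodic in $x$ with respect to a lattice $\Gamma\subset\R^2$ of rank two; it may be independent of $x$. The solutions we study are uniformly bounded, so we may assume that $f$ and its derivatives are bounded. Initial data are bounded and uniformly continuous. We write $z=(x,t)$ and
\[
Q(L)=\{|x|\le L,\ -L\le t\le0\},
\]
and $R_\phi$ denotes rotation by $\phi$. We fix a smooth nonincreasing function $\chi$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.

\begin{hypo}[Stable wave trains]\label{H1}
{\rm There are $k_*>0$, $\Omega_*\ne0$ and a function $u_\infty(\vt)$ of minimal period $2\pi$ such that $u_\infty(k\cdot x-\Omega_*t)$ solves (\ref{rd}) for $\ep=0$ and $|k|=k_*$. On $2\pi$-periodic functions, the operator
\[
L(l)=D(k\partial_\vt+il)^2+\Omega_*\partial_\vt+f_0'(u_\infty),\qquad l\in\R^2,
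\]
has its spectrum in the open left half-plane if $l\notin\Z k$. The same is true for $l=0$, except for an algebraically simple eigenvalue $0$. This eigenvalue continues as
\[
\lambda_0(l)=-ic_g\,k\cdot l/k_*-l^TD_{\rm eff}\,l+O(|l|^3),
\]
where $c_g>0$ and $D_{\rm eff}$ is positive definite.}
\end{hypo}

We put $T_\infty=2\pi/|\Omega_*|$. For a wave vector with $|k_0|=k_*$ we put $P_0=(k_0,-\Omega_*)$.

\begin{mydef}
{\rm A function $u$ is {\em $(\delta,k_0)$-regular} at $z$ if, for some $\vt$,
\[
|u(z+z')-u_\infty(\vt+P_0\cdot z')|\le\delta\qquad\mbox{for all }z'\in Q(1+2T_\infty).
\]
It is {\em $\delta$-outgoing} at $z$, from a center $p(t)$, if this holds with $k_0=k_*\frac{x-p(t)}{|x-p(t)|}$.}
\end{mydef}

\begin{hypo}[Archimedean spiral]\label{H2}
{\rm For $\ep=0$, (\ref{rd}) has a bounded solution with $u_*(x,t+T)=u_*(R_{-\omega T}x,t)$ for some $T>0$ and $\omega\in\R$. For every $\delta>0$, it is $\delta$-outgoing from the origin wherever $|x|$ is sufficiently large.}
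\end{hypo}

The translates of $u_*$ by $\SE$ and by time are
\[
U_q(x)=u_*(R_{\omega\theta-\varphi}(x-p),\theta),\qquad q=(p,\varphi,\theta)\in\R^2\times\R/2\pi\Z\times\R/T\Z,
\]
and $t\mapsto U_{q+tF_0}$ is a solution, where $F_0=(0,\omega,1)$. If $u_*$ rotates rigidly with frequency $\omega$, then $U_q$ does not depend on $\theta$, and we omit that variable. As in \cite{KL}, we assume for simplicity that there is no further symmetry, so that $q\mapsto U_q$ is an injective immersion. We denote its tangent space by $\cT_q$.

\begin{rmk}
{\rm Both hypotheses hold for $A_t=\Delta A+A-(1+ib)|A|^2A$ with $b\ne0$ small. By \cite{ABS,KH} there is a spiral $a(r)e^{i(\phi+\psi(r)-\Omega t)}$ in which $a$ increases to $a_\infty=(1-k^2)^{1/2}$, $\psi'\to k$ with $k\neq0$ small, and $\Omega=ba_\infty^2$. The identity $(ra^2\psi')'=bra^2(a^2-a_\infty^2)$ gives $bk<0$, so the group velocity $-2bk$ points outward. The growth rates of the wave train are
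\[
-|l|^2-a_\infty^2\pm\big(a_\infty^4+4(k\cdot l)^2+4iba_\infty^2\,k\cdot l\big)^{1/2},
\]
and their real parts are at most $-|l|^2/2$ when $k$ is small.}
\end{rmk}

Let $X_\eta$ be the space of continuous functions for which the norms
\[
\|v\|_{\eta,p}=\sup_x e^{-\eta|x-p|}|v(x)|
\]
are finite. Let $\mathcal P$ be the linearized flow along $u_*$ from time $0$ to time $T$, followed by the substitution $x\mapsto R_{\omega T}x$.

\begin{prop}\label{spec}
There is $\eta_1>0$ such that, for $0<\eta\le\eta_1$, the spectrum of $\mathcal P$ on $X_\eta$ outside the open unit disk consists of finitely many isolated eigenvalues of finite multiplicity. The sum $E$ of their generalized eigenspaces does not depend on $\eta$. On the spectral complement, the linearized flow decays at least at some rate $\nu(\eta)\in(0,c_g\eta/2)$.
\end{prop}

For rotating waves, compare \cite{SS}. Transporting $E$ by the group and by the linearized flow gives a smooth bundle of spaces $E_q\supset\cT_q$. Fix $R_*$ so large that the form $\int\chi(|x-p|/R_*)\,v\cdot w\,dx$ is definite on every $E_q$. Orthogonality will refer to this form. Let $\cV_q$ be the orthogonal complement of $\cT_q$ in $E_q$. The {\em center bundle} is
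\[
\cX=\{\xi=(q,y):y\in\cV_q\},\qquad \cX_\rho=\{\xi\in\cX:|y|<\rho\}.
\]

Let $\cN_\delta$ be the set of functions $u$ for which there is a $q$ with two properties: $|u-U_q|\le\delta$ on the disk $B(p,1/\delta)$, and for every $x$ there is an $s\in\R$ with $|u-U_{q+sF_0}|\le\delta$ on $B(x,1/\delta)$. This set contains the uniform $\delta$-neighbourhood of each $U_q$, and it allows unbounded phase shifts in the far field.

Since $U_q$ is not a wave train, $u\in\cN_\delta$ determines $q$ up to an error which vanishes with $\delta$. For small $\delta$, the implicit function theorem then selects a unique $q$ with $u-U_q\perp\cT_q$. We let $y$ be the projection of $u-U_q$ on $\cV_q$, and put $\xi(u)=(q,y)$. This is an equivariant smooth function of the restriction of $u$ to a disk around $p$.

\begin{theo}\label{main}
Assume Hypotheses \ref{H1} and \ref{H2}, and fix $\eta>0$ and $M\ge1$. There are $\delta_0,\rho,\nu,C>0$, a $C^M$ map $\cU:\cX_{2\rho}\times\{|\ep|<\rho\}\to X_\eta$ with values in $\cN_{\delta_0/2}$ and with $\xi(\cU(\xi,\ep))=\xi$, and a $C^M$ differential equation
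\begin{equation}\label{ode}
\dot\xi=\cF(\xi,\ep),\qquad\xi\in\cX_{2\rho},
\end{equation}
with the following properties.
\begin{enumerate}
\item[(i)] If $\xi(t)$ solves (\ref{ode}), then $\cU(\xi(t),\ep)$ solves (\ref{rd}).
\item[(ii)] Let $u$ solve (\ref{rd}) with $u(0)\in\cN_{\delta_0}$. For as long as $|y(t)|\le\rho$, the coordinates $\xi(u(t))$ remain defined and
\[
\|u(t)-\cU(\xi(u(t)),\ep)\|_{\eta,p(t)}\le Ce^{-\nu t}.
\]
If $|y(t)|\le\rho$ for all $t\geq0$, then for large $t$ the same estimate holds with a solution of (\ref{ode}) in place of $\xi(u(t))$.
\item[(iii)] A solution which stays in $\cN_{\delta_0}$ with $|y|\le\rho$ for all $t\le0$ lies in the range of $\cU(\cdot,\ep)$.
\item[(iv)] $\cU(\cdot,\ep)$ and $\cF(\cdot,\ep)$ are equivariant under every element of $\SE$ which preserves $f(\cdot,\cdot,\ep)$.
\item[(v)] At $y=0$ and $\ep=0$ we have $\cU=U_q$ and $\cF=F_0$, and the manifold is tangent to $E_q$.
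\end{enumerate}
\end{theo}

\noindent{\bf Interpretation}: If the core is stable, meaning that $E_q=\cT_q$, then there is no variable $y$ and (ii) applies for all time to all data in $\cN_{\delta_0}$, however far the spiral travels. If $u_*$ rotates rigidly and $f$ does not depend on $x$, then by (iv) equation (\ref{ode}) takes the form
\[
\dot p=R_\varphi\cF^p(y,\ep),\qquad\dot\varphi=\cF^\varphi(y,\ep),\qquad\dot y=\cF^y(y,\ep).
\]
This is the starting point of the analysis of meandering and resonant drift in \cite{B94,FSSW,GLM}, which therefore applies to Archimedean spirals.

\section{Preparing the far field}

Where $u$ is regular with small $\delta$, we define its {\em phase} $\Phi(z)\in\R/2\pi\Z$ as the unique minimizer $\vt$ of $\int_{-T_\infty}^0|u(x,t+s)-u_\infty(\vt-\Omega_*s)|^2ds$. A difference $\Phi(z)-\Phi(z')$ always means the increment of a continuous lift along the segment. If $u$ is $(\delta,k_0)$-regular on this segment, then
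\begin{equation}\label{crude}
|\Phi(z)-\Phi(z')-P_0\cdot(z-z')|\le C\delta(1+|z-z'|).
\end{equation}
An {\em event} is a point of $\Gamma\times\R$ at which $\Phi=0$ modulo $2\pi$. Since $\Omega_*\ne0$, in a regular region every point has an earlier event within a bounded distance. Near phase zero, events are characterized by $\cE u=0$, where
\[
\cE v(z)=\int_{-T_\infty}^0v(x,t+s)\cdot u_\infty'(-\Omega_*s)\,ds\Big/\int_{-T_\infty}^0|u_\infty'(-\Omega_*s)|^2ds .
\]
Integration by parts shows that $\partial_t\cE v$, like $\cE v$, is bounded by a local supremum of $|v|$.

\begin{prop}\label{trains}
For small $\ep$ and $|k|-k_*$, (\ref{rd}) has a solution
\[
W_k(z)=\hat W_k(x,P(k)\cdot z),\qquad P(k)=(k,-\Omega_\ep(k)),\qquad\cE W_k(0)=0,
\]
where $\hat W_k$ is a function on $\R^2/\Gamma\times\R/2\pi\Z$. The pair $(\hat W_k,\Omega_\ep(k))\in C^1\times\R$ is a $C^1$ function of $(k,\ep)$, and $\Omega_0$ depends only on $|k|$. For $\ep=0$ and $|k|=k_*$, the pair equals $(u_\infty,\Omega_*)$ and $\nabla\Omega_0=c_gk/k_*$.
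\end{prop}

The wave $W=W_k$ is periodic with respect to the space-time lattice
\[
\Lambda_k=\{\lambda=(\lambda_x,\lambda_t)\in\Gamma\times\R:\ P(k)\cdot\lambda\in2\pi\Z\}.
\]
So is $W'=-\partial_tW/\Omega_\ep(k)$, which solves $v_t=L_kv$, where $L_k=D\Delta+f_u(W,x,\ep)$. Let $G(z,z')$ be the fundamental solution of this equation.

\begin{prop}\label{green}
Uniformly for small $\ep$ and $|k|-k_*$, and for $s=t-t'\ge1$,
\begin{equation}\label{G}
|G(z,z')-g_s(\zeta)W'(z)\tilde W(z')^T|\le Ce_s(\zeta)g_s(\zeta),\qquad\zeta=x-x'-\bc s,
\end{equation}
where
\[
e_s(\zeta)=\min(1,|\zeta|/s+s^{-1/2}),\quad g_s(\zeta)=c_0s^{-1}e^{-sI(\zeta/s)},\quad\textstyle\int g_s=1+O(s^{-1/2}).
\]
Here $I$ is convex, $I(0)=0$, $I(w)\ge c\min(|w|,|w|^2)$ and $|\nabla I(w)|\le C\min(1,|w|)$. The function $\tilde W$ has the same form as $W$. Its profile, in the uniform norm, and $\bc$ are continuous in $(k,\ep)$. For $\ep=0$ and $|k|=k_*$, we have $\bc=c_gk/k_*$, and $\tilde W\cdot W'$ is a function of $P(k)\cdot z$ with mean $1$.
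\end{prop}

Propositions \ref{spec}, \ref{trains} and \ref{green} are proved in Appendix A. The properties of $I$ give, for small $a\ge0$,
\begin{equation}\label{gprop}
|\nabla_{\zeta,s}\log g_s|\le Ce_s,\qquad\int g_se^{a|\zeta|}d\zeta\le Ce^{Ca^2s}.
\end{equation}
Hence, for $\ep=0$, $k=k_*e$ with $|e|=1$, and small $\eta$,
\begin{equation}\label{conv}
\int|G(z,z')|e^{\eta e\cdot x'}dx'\le Ce^{\eta e\cdot x-c_g\eta s/2}.
\end{equation}

The next lemma says that a regular solution is locally much closer to a wave train with a slightly different wave vector.

\begin{lemma}\label{local}
There is $C$ such that for all $\gamma,L_0>0$ there are $\delta_1,L_1>0$ with the following property. Let $\delta\le\delta_1$ and $|\ep|\le\delta^2$, and let the solution $u$ be $(\delta,k_0)$-regular on $z_0+Q(L_1)$. Then for some $b\in\R^2$, $u$ is $(\gamma\delta+C|b|,k_0)$-regular at $z_0$, and
\[
\Phi(z)-P_0\cdot z-b\cdot(x-tc_gk_0/k_*)
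\]
has oscillation at most $C\delta$ on $z_0+Q(L_0)$.
\end{lemma}
\proof Take any sequence with $\delta\to0$ and $L_1\to\infty$. By (\ref{crude}), the functions $(u(z_0+z)-u_\infty(\Phi(z_0)+P_0\cdot z))/\delta$ converge along a subsequence to a solution $v$, on $t\le0$, of the unperturbed equation linearized at a wave train $W$. Moreover $|v|\le C(1+|z|)$, and $v(\cdot+\lambda)-v$ is bounded for each $\lambda\in\Lambda_{k_0}$.

Letting $s\to\infty$ in (\ref{G}) shows that a bounded solution on $t\le0$ is a constant multiple of $W'$. Thus $v(\cdot+\lambda)-v=a(\lambda)W'$ with $a$ linear. The solution $\partial_kW_k$ is the sum of $(x-\bc t)W'$ and a periodic function. After subtracting $b'\cdot\partial_kW_k$ with a suitable $|b'|\le C$, we have $a(\lambda)=a_0\lambda_t$. Then $v-a_0tW'$ is periodic, so $v$ extends to a solution for all $t$. Since $\sup_s\int|G|\,dx'<\infty$, it cannot grow linearly. Hence $a_0=0$, and $v$ is a multiple of $W'$. The lemma follows with $b=\delta b'$. \qed

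\section{A Harnack inequality for the phase}

Let $\bar v(x,t)$ be the supremum of $|v(\cdot,t)|$ on $B(x,2\pi/k_*)$. Throughout this section $n=\log(1/\sigma)$. We show that a perturbation of $W_k$ whose phase has one sign, and nearly vanishes at one point, is small on a box of size $n$.

\begin{prop}\label{harnack}
For every $K$ there are $K',\mu,\sigma_0>0$ with the following property. Let $|\ep|+||k|-k_*|\le\mu$ and $\sigma\le\sigma_0$. Suppose that on $Q(K'n)$
\[
|v|\le\mu,\qquad|v_t-L_kv|\le\bar v^2+\sigma,\qquad\cE v(\lambda)\ge-\sigma\quad(\lambda\in\Lambda_k,\ \lambda_t\le-1),
\]
and that $\cE v(0)\le\sigma$. Then $|v|\le\sigma^{0.995}$ on $Q(Kn)$.
\end{prop}
\proof We choose $\gamma,1/s_0,\kappa,b,\alpha,\mu,1/K',\sigma_0$ in this order, each small in terms of those before it. Constants in $O(\cdot)$ are independent of all of them. The constants $C,c$ may depend on $\gamma,s_0,\kappa,b,\alpha$, but not on $\mu$.

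A {\em weight} is a positive function $w$ on $\R^2$ with $\int w=O(1)$ and $|\nabla\log w|\le\kappa$. If $w$ is a weight, so is
\[
w^s(x')=\int w(x)g_s(x-x'-\bc s)\,dx .
\]
We multiply $v$ by a cutoff in $x$, so that the hypotheses hold on the whole plane, up to errors $O(1)$ in $|x|\ge K'n/2$. All times and translations below are at most $Cn$, and all weights and kernels used decay exponentially. For large $K'$ these errors therefore contribute at most $C\sigma$ to each estimate, and we do not mention them again.

\step{Step 1.} For every weight and $s\ge s_0$,
\begin{equation}\label{adj}
\int w(x)\tilde W(z)^TG(z,z')\,dx=w^s(x')\big(\tilde W(z')^T+O(\gamma)\big).
\end{equation}
Indeed, $w^s(x')\ge w(x'+\bc s)/O(s)$, while the region $|\zeta|\ge\gamma s$ contributes $w(x'+\bc s)$ times a factor exponentially small in $s$. Hence $\int we_sg_s=O(\gamma)w^s$. Also $\tilde W\cdot W'-1$ is the divergence of a bounded field, up to $O(\gamma)$, and $|\nabla(wg_s)|=O(\kappa+e_s)wg_s$. So (\ref{adj}) follows from (\ref{G}) and an integration by parts.

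\step{Step 2.} We claim that there is $C_1=O(1)$ such that, at each time $t\ge-Cn$,
\begin{equation}\label{pos}
\int w\bar v\le2C_1\int w\,\tilde W\cdot v+C\sigma .
\end{equation}
By Duhamel's formula, Gronwall's inequality, (\ref{G}) and (\ref{gprop}), we have $v=A(x)W'+O(B(x))$ at all points within a bounded distance of $(x,t)$ and not later than $t$, where
\[
A=\int g_{s_0}\,(\tilde W\cdot v)(x',t-s_0)\,dx',\quad
B=\int(e_{s_0}+C\mu)g_{s_0}\,\bar v(x',t-s_0)\,dx'+C\sigma .
\]
Applying $\cE$ at a nearby point of $\Lambda_k$ gives $A\ge-O(B)$. Hence $\bar v(x,t)\le C_1A+O(B)$.

Let $X_j$ and $Y_j$ be the integrals of $\bar v$ and of $\tilde W\cdot v$ at time $t-js_0$ against $w(\cdot+j\bc s_0)$. The last inequality, (\ref{adj}), and $w^{s_0}=(1+O(\gamma))w(\cdot+\bc s_0)$ give
\[
X_j\le C_1Y_{j+1}+O(\gamma)X_{j+1}+C\sigma,\qquad|Y_j-Y_{j+1}|\le O(\gamma)X_{j+1}+C\sigma .
\]
Let $X$ be the maximum of $2^{-j}X_j$ over $0\le j\le\lceil2n\rceil$. The last term in this maximum is $O(\sigma)$, so $X\le C_1\max(Y_0,0)+O(\gamma)X+C\sigma$. This proves (\ref{pos}) if $Y_0\ge0$. If $Y_0<0$, it gives $X_0+|Y_0|\le C\sigma$, and (\ref{pos}) holds again.

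\step{Step 3.} Let $w_x$ be the multiple of $e^{-\kappa|\cdot-x|}$ with integral $1$, and put
\[
J(z,s)=\int w_x^s\,\bar v(\cdot,t-s)+\sigma/\mu .
\]
Let $Y(s)$ be $\sigma/\mu$ plus the pairing of $v(\cdot,t-s)$ with the left side of (\ref{adj}), for $w=w_x$. By (\ref{adj}) and (\ref{pos}), $cJ\le Y\le CJ$ for $s\geq s_0$. The left side of (\ref{adj}) solves the adjoint equation, and $|v_t-L_kv|\le\mu\bar v+\sigma$, so $|Y'|\le C\mu J$. Therefore
\begin{equation}\label{twoside}
ce^{-C\mu s}J(z,s_0)\le J(z,s)\le Ce^{C\mu s}J(z,s_0),\qquad s\ge s_0 .
\end{equation}
Also $\bar v(z)\le CJ(z,s_0)$. Put $m=J(0,s_0)$ and $S=\log(1/m)$. Then $\sigma/\mu\le m\le C\mu$, so $S$ is large and $S\le n$.

\step{Step 4.} We claim that
\begin{equation}\label{wang}
\bar v(z)\le Cm\,e^{\alpha(S+|z|)}\qquad(t\le0).
\end{equation}
This is trivial if $|z|\ge n/\alpha$. Otherwise, fix $b'\ll\alpha$, let $s=(S+|z|)/b'^3$, and compare $J(z,s+t)$ with $J(0,s)$. Both are integrals at time $-s$. Where $|x'+\bc s|\le b's$, (\ref{gprop}) gives $w_x^{s+t}\le Ce^{\alpha|z|/2}w_0^s$. On the complement, $w_x^{s+t}$ has integral at most $Ce^{-c_1b'^2s}\le Cm$, where $c_1>0$ is an absolute constant. Thus $J(z,s+t)\le Ce^{\alpha|z|/2}J(0,s)+Cm$. Two applications of (\ref{twoside}) give (\ref{wang}), since $C\mu s\le\alpha(S+|z|)/4$.

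\step{Step 5.} We compute $\cE v(0)$ by Duhamel's formula from time $-S$. Where $|\zeta|\le bS$, the logarithmic gradient of $g_S$ is much smaller than $\gamma\kappa$. There $g_S=(1+O(\gamma))w_0^S$, and hence $\cE G=w_0^S(\tilde W^T+O(\gamma))$.

By (\ref{gprop}) and (\ref{wang}), the integral of $(g_S+w_0^S)\bar v$ over $|\zeta|\ge bS$ is at most $Cm^{1+c_1b^2-O(\alpha)}$, and the inhomogeneous term is at most $CS(\sigma+m^{2-O(\alpha)})$. Using (\ref{pos}) and (\ref{twoside}), we obtain
\[
\sigma\ge\cE v(0)\ge c\,m^{1+C\mu}-Cm^{1+c_1b^2/2}-C(n+1/\mu)\sigma .
\]
For small $\mu$, the second term is less than half the first. Hence $m\le\sigma^{0.999}$, and the conclusion follows from (\ref{wang}) if $\alpha K$ is small. \qed

\begin{lemma}\label{flat}
For every $K$ there are $\delta_1,\sigma_0>0$ with the following property. Let $\sigma\le\sigma_0$ and $|\ep|+|k-k_0|\le\delta_1$. Let $z_0$ be an event of a solution $u$ which is $(\delta_1,k_0)$-regular on $z_0+Q(n^2)$, and put
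\[
a(z)=\Phi(z_0+z)-\Phi(z_0)-P(k)\cdot z .
\]
If $a\ge-\sigma$ at all events of this box, or $a\le\sigma$ at all of them, then $|u(z_0+\cdot)-W_k|\le\sigma^{0.99}$ on $Q(Kn)$.
\end{lemma}
\proof The two cases are alike, so let $a\ge-\sigma$ at events. We may take $z_0=0$. The function $a$ need not be small, so we truncate it. Let $\mu_1$ be small and $\delta_1\le\mu_1^2$. By (\ref{crude}), a mollification $\tilde a$ of $a$, using only earlier times, satisfies $|\tilde a-a|+|\nabla\tilde a|+|\nabla^2\tilde a|\le C\delta_1$ and $\tilde a\ge-C\delta_1$. Put
\[
v=\chi(\tilde a/\mu_1)(u-W)+(1-\chi(\tilde a/\mu_1))\mu_1W' .
\]
Then $|v|\le C\mu_1$. Within a bounded distance of a point where $\tilde a\ge\mu_1/2$, we have $v=a_1W'+O(\mu_1^2)$ with $a_1\ge\mu_1/3$. So $\bar v\ge c\mu_1$ there, and $\cE v>0$ on $\Lambda_k$.

The residual $v_t-L_kv$ is $O(|v|^2)$ where $\tilde a<\mu_1$, is zero where $\tilde a>2\mu_1$, and is $O(\mu_1^2)$ in between, by the interior gradient estimate for $u-W$. It is therefore at most $C\bar v^2$, with $C$ independent of $\mu_1$.

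If $\lambda\in\Lambda_k$, $\lambda_t\le-1$ and $\tilde a(\lambda)<\mu_1/2$, then there is an event $\lambda+(0,s)$ with $|s|\le C\mu_1$, at which $a=\Omega_\ep(k)s$. Since $\partial_t\cE u=-\Omega_*+O(\mu_1)$ nearby, $\cE v(\lambda)=\cE u(\lambda)=(1+O(\mu_1))a\ge-2\sigma$. Finally, $\cE v(0)=0$. Proposition \ref{harnack} applies to a fixed multiple of $v$. Its conclusion forces $\tilde a<\mu_1/2$, so $v=u-W$ on $Q(Kn)$. \qed

For $P=(P_x,P_t)$ define $\cH(P)=P_t+\Omega_\ep(P_x)$. The next result is our substitute for the comparison principle. Its error is almost quadratic in $\sigma$, because the medium and the wave look the same from any two events.

\begin{prop}\label{two}
There are $\delta_*,\sigma_*,C>0$ with the following property. Let $|\ep|\le\delta_*$, $\sigma\le\sigma_*$ and $|P-P'|\le\sigma$. Let $z_0,z_0'$ be events of a solution which is $(\delta,k_0)$-regular on $z_0+Q(n^2)$ and on $z_0'+Q(n^2)$, where $\delta\le\delta_*$. Suppose that
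\begin{align*}
Y(e,e')={}&P\cdot e-P'\cdot e'+\sigma|e-e'|^2+\sigma^2(|e|^2+|e'|^2)\\
&-[\Phi(z_0+e)-\Phi(z_0)]+[\Phi(z_0'+e')-\Phi(z_0')]
\end{align*}
is nonnegative for all events $z_0+e$ and $z_0'+e'$ in these boxes. Then $|P-P_0|\le C(\delta+\sigma)$, and:
\begin{enumerate}
\item[(a)] $\cH(P)-\cH(P')\le\sigma^{1.8}$;
\item[(b)] if $\cH(P)-\cH(P')\ge-\sigma^{1.1}$, then within distance $C$ of any point of $Q(n)$ there are such $e,e'$ with $Y(e,e')\le\sigma^{1.05}$.
\end{enumerate}
\end{prop}
\proof One of the vectors $\pm(P-P_0)$ has nonpositive time component. Use $Y(e,0)\ge0$ or $Y(0,e')\ge0$ at an event a large fixed distance away in that direction. Together with (\ref{crude}), this gives $|P-P_0|\le C(\delta+\sigma)$.

Put $k=P_x$, $k'=P_x'$, $v=u(z_0+\cdot)-W_k$ and $v'=u(z_0'+\cdot)-W_{k'}$. Define $a$ and $a'$ as in Lemma \ref{flat}. At events we have
\[
a(e)\le\cH(P)e_t+C\sigma n^4,\qquad a'(e')\ge\cH(P')e'_t-C\sigma n^4 .
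\]
If $\cH(P)\ge0$, Lemma \ref{flat} gives $v=O(\sigma^{0.985})$ near the origin. The first inequality, at the event one period earlier, then gives $\cH(P)=O(\sigma^{0.985})$. The case $\cH(P')\le0$ is symmetric. As $\cH(P)-\cH(P')=O(\sigma)$, both numbers are $O(\sigma^{0.985})$ in all cases. Now Lemma \ref{flat} applies at both points with $\sigma^{0.98}$ in place of $\sigma$. So $|v|,|v'|\le\sigma^{0.97}$ on $Q(Kn)$, where $K$ is a large fixed number.

For $\lambda\in\Lambda_k\cap Q(Kn/2)$ with $\lambda_t\le-1$, there are events with $e,e'=\lambda+O(\sigma^{0.97})$. Expanding $\cE u=0$ at these events gives
\[
\cE v(\lambda)=c_ka(e)+O(\sigma^{1.94}),\qquad\cE v'(\lambda)=c_ka'(e')+O(\sigma^{1.94}),
\]
where $c_k=\cE W_k'(0)$ is close to $1$. With $h=\cH(P)-\cH(P')$, it follows that
\begin{equation}\label{gap}
\cE(v'-v)(\lambda)=c_k\big(Y(e,e')+h|\lambda_t|\big)+O(\sigma^{1.94}).
\end{equation}
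Moreover $\cE(v'-v)(0)=0$, and $|(\partial_t-L_k)(v'-v)|\le C\sigma^{1.94}$ because $|W_k-W_{k'}|\le C\sigma n$.

Suppose $h\ge-\sigma^r$, with $r=1.1$ or $r=1.9$. Proposition \ref{harnack}, with $Cn\sigma^r$ in place of $\sigma$, gives $|v'-v|\le\sigma^{0.98r}$ on $Q(2n)$. Insert this in (\ref{gap}). The choice $r=1.9$ yields (a), and $r=1.1$ yields (b). \qed

\section{The far field of a moving core}

The main result of this section uses nothing about the core except that it moves slowly.

\begin{theo}\label{far}
Assume Hypothesis \ref{H1}. For every small $\delta>0$ there are $\delta',R_1>0$ such that the following holds for $|\ep|\le\delta'$ and $R_0\ge R_1$. Let $|\dot p|\le\delta'$ on $[0,t_1]$, and put $d(z)=\min(t,|x-p(t)|)$. Let $u$ be bounded and uniformly continuous on $\R^2\times[0,t_1]$, and solve (\ref{rd}) where $d>R_0/2$. If $u$ is $\delta'$-outgoing wherever $R_0\le d\le R_0^3$, then it is $\delta$-outgoing wherever $d\ge R_0$.
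\end{theo}

We shall estimate the slope of the phase on a large scale. The following lemma brings such an estimate down to bounded scales.

\begin{lemma}\label{lip}
Let $0<\delta_2\le\delta\le\min(\delta_*,\sigma_*)$, with $\delta$ small and $|\ep|\le\delta_*$. Let $H$ be large in terms of $\delta_2$, and put $L=H^{2.2}$. Let the solution $u$ be $(\delta,k_0)$-regular on a translate of $Q(L)$, and put $\phi=\Phi-P_0\cdot z$. Suppose that $|\phi(z)-\phi(z')|\le\delta_2|z-z'|$ whenever $H\le|z-z'|\le2H$. Then all events in the corresponding translate of $Q(H/2)$ satisfy
\[
|\phi(z)-\phi(z')|\le2\delta_2|z-z'|+C\delta ,
\]
with $C$ independent of $\delta$, $\delta_2$ and $H$.
\end{lemma}
\proof We write the proof for $Q(L)$ itself. Let
\[
F(h)=\int_0^{|h|}\big(1+\log^{-1/2}(3+r)\big)\,dr,
\]
and let $\Pi\ge0$ be smooth, zero on $Q(1/4)$, and at least $1$ on $Q(1)\setminus Q(1/2)$. Maximize
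\[
Z(z,z')=\phi(z)-\phi(z')-\delta_2F(z-z')-H\Pi(z/L)
\]
over pairs of events in $Q(L)$ with $|z-z'|\le2H$. Let the maximum be attained at $(z_0,z_0')$, and put $h=z_0-z_0'$. It suffices to show that the maximum is at most $C\delta$. If not, then $z_0\in Q(L/2)$ and $|h|<H$, and by (\ref{crude}) we may assume that $|h|$ exceeds any given absolute constant.

Put $\sigma=\delta_2/|h|$. Since $F$ is a concave function of $|h|$ with slope at most $2$, $\delta_2F(h+e)$ exceeds its linearization by at most $\sigma|e|^2$. So Proposition \ref{two} applies, with $P'=P_0+\delta_2\nabla F(h)$ and $P-P'=O(H^{-1.2})$. This difference is much smaller than $\sigma^{1.1}$.

Take a point of $Q(n)$ on the line $\R h$, at distance $\log|h|$ from the origin. Part (b) gives $e,e'$ within distance $C$ of it with $Z(z_0+e,z_0'+e')\ge Z(z_0,z_0')-\sigma^{1.05}$. Therefore
\begin{align*}
\sigma^{1.05}&\ge Z(z_0+e,z_0')+Z(z_0,z_0'+e')-Z(z_0,z_0')-Z(z_0+e,z_0'+e')\\
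&=-\delta_2\int_0^1\!\!\int_0^1\nabla^2F(h+se-s'e')(e,e')\,ds\,ds'\ \ge\ \sigma\big(c\log^{1/2}|h|-C\big).
\end{align*}
The last step holds because the radial second derivative of $F$ is at most $-c|h|^{-1}\log^{-3/2}|h|$, the transverse ones are at most $C/|h|$, and the transverse components of $e$ and $e'$ are bounded. For large $|h|$ this is a contradiction. \qed

\noindent{\bf Proof of Theorem \ref{far}}\hspace{0.2in}
We choose $\gamma,\delta,\delta',1/R_1$ in this order, each small in terms of those before it. The constants $C$ are independent of them. We may assume that $\ep_1=\|\Omega_\ep-\Omega_0\|_{C^1}\le\gamma\delta$. Suppose that the conclusion holds for $t\le t^*$. By uniform continuity, it suffices to improve $\delta$ to $\delta/2$ at all points with $d\ge R_0^3$ and $t\le t^*$. All points below have $t\le t^*$.

\step{Step 1: comparison.} Let $R=d(z_0)\ge R_0^2$ and $\tau=R^{0.42}$, and place the origin at $p(t_0)$. We consider two kinds of isometry $S$.
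\begin{itemize}
\item $S$ is a time shift by $-\tau'$, with $0<\tau'\le\tau$. We put $A=\Omega_*\tau'$ and let $t_-=r_-$ be any number in $[\gamma R,R/2]$.
\item $S$ is the rotation by the angle $\tau/|x_0|$, and $R\ge R_0^3/2$. We put $A=0$, $t_-=R^{0.41}$ and $r_-=\gamma R$.
\end{itemize}
Let $\psi(z)=\Phi(Sz)-\Phi(z)-A$. Take a smooth nondecreasing $\varpi$ with $\varpi(s)=0$ for $s\le1$ and $\varpi(s)=s$ for $s\ge2$, and put
\[
\Pi(z)=\tau\varpi\Big(\frac{|x|-|x_0|+c_g(t_0-t)/2}R\Big)+\tau\varpi\Big(\frac{|x-x_0|-2c_g(t_0-t)}R\Big).
\]
This function is nondecreasing along any motion with velocity near $c_gx/|x|$. Let
\[
\mathcal D=\{t_-\le t\le t_0,\ |x|\ge r_-,\ \Pi\le\tau\},
\]
and let $\mathcal D_-$ be the part of $\mathcal D$ where $t=t_-$ or $|x|=r_-$. The diameter of $\mathcal D$ is at most $CR$. So $|p(t)|\le C\delta'R$ on $\mathcal D$, and $|\psi|\le\tau/4$ there by (\ref{crude}). We claim that
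\begin{equation}\label{comp}
|\psi(z_0)|\le\sup_{\mathcal D_-}|\psi|+CR^{0.4}+C\ep_1\tau ,
\end{equation}
where $\ep_1$ is replaced by $0$ in the case of a time shift.

Put $\sigma=R^{-0.4}$ and $\beta=R^{-0.7}+C\ep_1\tau/R$. Maximize
\[
Z(z,z')=\Phi(z)-\Phi(z')-A-\tfrac\sigma2|z-Sz'|^2-\Pi(z')-\beta(t'-t_0)
\]
over events with $z'\in\mathcal D$, $t\le t_0$ and $|z-Sz'|\le R^{0.405}$. The maximum is at least $\psi(z_0)-C$. At a maximizing pair, (\ref{crude}) gives $|z-Sz'|\le C/\sigma$ and
\[
Z\le\psi(z')-\Pi(z')+CR^{0.4}+C\beta R .
\]
This gives the upper bound for $\psi(z_0)$ if $\Pi(z')\ge\tau/2$, or if $z'$ is within $\log^2R$ of $\mathcal D_-$.

Otherwise Proposition \ref{two} applies, with
\[
P=\sigma(z-Sz'),\qquad P'=S_0^TP-\nabla\Pi(z')-(0,\beta),
\]
where $S_0$ is the linear part of $S$. Since $\Omega_0$ is isotropic, $|\cH(P)-\cH(S_0^TP)|\le C\ep_1\tau/R$. Since $\nabla\Omega_\ep$ is close to $c_gx'/|x'|$ near $P_x$, subtracting $\nabla\Pi$ does not increase $\cH$. Hence $\cH(P)-\cH(P')\ge R^{-0.7}>\sigma^{1.8}$, contradicting part (a). The lower bound for $\psi(z_0)$ is proved in the same way, changing the sign of $\Phi(z)-\Phi(z')-A$ and exchanging the roles of the two points. This proves (\ref{comp}).

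\step{Step 2: the frequency.} Let $\tau_i=2^i$ and $r_i=\tau_i^{1/0.42}$, so that $5<r_{i+1}/r_i<6$. Let $A_i$ be the supremum of
\[
|\Phi(x,t-\tau_i)-\Phi(x,t)-\Omega_*\tau_i|/\tau_i
\]
over $r_i\le d(z)\le r_{i+1}$. Apply (\ref{comp}) with $\tau'=\tau_{i+1}$ and $t_-=r_-=2r_i$. On $\mathcal D_-$, the shift splits into two shifts controlled by $A_i$. Hence $A_{i+1}\le A_i+Cr_i^{-0.02}$. For the first $i$ with $r_i\ge R_0^2$, the hypothesis gives $A_i\le C\delta'$. Summing, we obtain $A_i\le\gamma\delta$ for all later $i$.

\step{Step 3: the direction.} Let $S$ be the rotation. Where $|x|=\gamma R$, it moves points by at most $\gamma\tau$, almost along the wave fronts, so $|\psi|\le C\gamma\delta\tau$. Where $t=R^{0.41}$, we move $z$ and $Sz$ back to time $R_0$, which changes $\psi$ by at most $C\delta R^{0.41}$. At that time $u$ is $\delta'$-outgoing, so $|\psi|\le C\delta'\tau/\gamma$. Thus (\ref{comp}) gives $|\psi(z_0)|\le C\gamma\delta\tau$.

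\step{Step 4: conclusion.} Let $R=d(z_0)\ge R_0^3$, $H=R^{0.44}$ and $L=H^{2.2}=R^{0.968}$. Let $e$ be the direction of $x_0-p(t_0)$, and put $k_0=k_*e$. On $z_0+Q(2L)$ the solution is $(2\delta,k_0)$-regular.

Consider $\phi=\Phi-P_0\cdot z$ on a segment of length at most $CH$ in $z_0+Q(3L/2)$. It varies by at most $C\gamma\delta H$ if the direction of the segment is $(0,1)$, by Step 2, or $(e^\perp,0)$, by Step 3. The same holds for the direction $(c_ge,1)$, by Lemma \ref{local} applied on pieces of length $1/\gamma$. These directions span $\R^3$. So Lemma \ref{lip} applies with $\delta_2=C\gamma\delta$.

Now apply Lemma \ref{local} at $z_0$ with $L_0=1/\gamma$. Comparing the two lemmas at a pair of events separated by about $L_0/2$ in the direction of $b$, we find $|b|\le C\gamma\delta$. Thus $u$ is $C\gamma\delta$-outgoing at $z_0$, and $C\gamma\le1/2$. \qed

\section{The invariant manifold}

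We now prove Theorem \ref{main}. Decreasing $\eta$ strengthens the theorem, so we replace $\eta$ by $\min(\eta,\eta_1)/(M+1)$, and prove smoothness into $X_{(M+1)\eta}$. We fix $\nu>0$ with $j\nu<\nu(j\eta)$ for $1\le j\le M+1$.

To keep $y$ small in backward time, we add a weak repulsion supported near the core:
\begin{equation}\label{mod}
u_t=D\Delta u+f(u,x,\ep)+\cK(\xi(u)),\quad
\cK=\nu_0\Big(1-\chi\Big(\frac{|y|}{2\rho}\Big)\Big)\chi_R\,y ,
\end{equation}
where $\chi_R=\chi(|x-p|/R)$ and $R\ge2R_*$. This is (\ref{rd}) when $|y|\le2\rho$. As a map into any of our weighted spaces, $\cK$ has local Lipschitz constant at most $C\nu_0$, uniformly in $\rho$ and $R$.

A solution of (\ref{mod}) is {\em $\delta$-admissible} if it stays in $\cN_\delta$ and $|\ep|,\nu_0,\sup|\cK|\le\delta$. It is {\em ancient} if it is defined for all $t\le0$. Put $\beta(t)=\|u(t)-U_{q(t)}\|_{\eta,p(t)}$. Differentiating the orthogonality condition, and moving the Laplacian onto the test functions, we get
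\begin{equation}\label{speed}
|\dot q-F_0|\le C(\beta+|\ep|).
\end{equation}
For a solution $u$ on $[t_-,0]$, where $t_-=-\infty$ is allowed, let
\[
w=e^{\eta|x-p(t)|-\nu t},\qquad[V]_j=\sup|V|/w^j .
\]

\begin{lemma}\label{dich}
There are $\delta,C>0$ such that the following hold.
\begin{enumerate}
\item[(a)] If $u$ and $u'$ are $\delta$-admissible on $[t_-,0]$, with parameters $\ep$ and $\ep'$ and the same map $\cK$, then
\[
[u-u']_1\le C\big({\rm dist}(\xi(0),\xi'(0))+|\ep-\ep'|+e^{\nu t_-}(\beta(t_-)+\beta'(t_-))\big).
\]
The last term is absent if $t_-=-\infty$.
\item[(b)] If $u$ is ancient and $\delta$-admissible, and $V$ is a bounded solution of the linearization of (\ref{mod}) along $u$ with a forcing term $F$, then for $1\le j\le M+1$
\[
[V]_j\le C\big(|D\xi(u(0))V(0)|+[F]_j\big).
\]
\end{enumerate}
\end{lemma}
\proof Suppose that (a) fails along a sequence with $\delta\to0$ and $C\to\infty$. We pass to subsequences freely. Choose $z_i$ where $|u-u'|/w$ attains at least half its supremum. Put $A=|u-u'|(z_i)$, which is bounded, and $V=(u-u')/A$. Then
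\begin{equation}\label{Vb}
|V(z_i)|=1,\qquad|V|\le2w/w(z_i),
\end{equation}
and the three terms on the right of (a) are $o(A/w(z_i))$.

We translate $z_i$ to the origin. By Hypothesis \ref{H2}, each of $u$ and $u'$ converges locally uniformly to an exact spiral if its center stays bounded. Otherwise it converges to an exact wave train directed away from its center.

\step{Case 1: $r=|x_i-p(t_i)|\to\infty$.} Let $e$ be the limiting direction of $x_i-p(t_i)$. On bounded time intervals, (\ref{Vb}) shows that $u-u'=O(Ae^{-\eta r})$ near the core of $u$. So ${\rm dist}(\xi,\xi')=O(Ae^{-\eta r})$. Both limits are therefore wave trains with wave vector $k_*e$. Their difference is $O(e^{\eta e\cdot x})$, so they coincide, and $A\to0$.

Hence $V$ converges to a nonzero solution of the equation linearized at the wave train, bounded by $2e^{\eta e\cdot x-\nu t}$. If $t_i-t_-$ stays bounded, its initial value is zero, because $\partial_qU_q$ grows at most linearly in $|x-p|$. Otherwise it is ancient, and it vanishes by (\ref{conv}) since $\nu<c_g\eta/2$. Both are contradictions.

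\step{Case 2: $r$ is bounded.} The limits of $u$ and $u'$ again coincide. If $t_i$ is bounded, this follows from ${\rm dist}(\xi(0),\xi'(0))\to0$. If $t_i\to-\infty$, their difference at each $x$ is almost periodic in $t$ and tends to zero as $t\to\infty$.

So $A\to0$, and $V$ converges to a nonzero solution of the equation linearized at a spiral, bounded by $Ce^{\eta|x|-\nu t}$. It is ancient or starts in the tangent space. By Proposition \ref{spec}, it takes values in the spaces $E_q$. If $t_i\to-\infty$, it decays exponentially as $t\to\infty$, which is impossible in $E_q$. If $t_i$ is bounded, its final value is annihilated by $D\xi(U_q)$, which is injective on $E_q$. This proves (a).

The proof of (b) is the same, with $w^j$ in place of $w$ and with no second solution to identify. \qed

We fix this $\delta$ and take $\nu_0=\delta$. Comparing an admissible $u$ on $[t_-,t]$ with the exact spiral through $q(t)$, we obtain
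\begin{equation}\label{beta}
\beta(t)\le C\big(|y(t)|+|\ep|+e^{-\nu(t-t_-)}\beta(t_-)\big).
\end{equation}

\begin{lemma}\label{ybound}
There are $R,\delta_1>0$ and $C_1\ge2$ with the following property, for every $\rho$. Let $u$ be $\delta$-admissible on $[t_-,0]$, with $u(t_-)$ of the form $U_q+\chi_Ry$, and with $|y(t)|\le\delta_1$ throughout. If $|y(0)|\le2\rho$ and $|\ep|\le\rho$, then $|y(t)|\le C_1\rho$ throughout.
\end{lemma}
\proof Otherwise there is a sequence with $R\to\infty$ along which $Y=\max|y|=|y(t_i)|$ satisfies $Y\to0$ and $\rho/Y\to0$. By (\ref{speed}) and (\ref{beta}), the functions $(u(t_i+t)-U_{q(t_i)+tF_0})/Y$, centered at $p(t_i)$, converge to a limit $V$ with $\|V(t)\|_{\eta,0}\le C(1+|t|)$. It solves the linearized equation with the added term $\nu_0y_\infty$, where $y_\infty$ is the projection of $V$ on $\cV_q$. Moreover $|y_\infty|\le1=|y_\infty(0)|$.

The added term lies in $E_q$, and so does the initial value if there is one. Hence $V(t)\in E_q$, by Proposition \ref{spec}. In the quotient $E_q/\cT_q$, the function $e^{-\nu_0t}V$ evolves by the linearized flow, whose multipliers have modulus at least $1$. So $y_\infty$ cannot vanish, and it cannot stay bounded as $t\to\infty$. The first happens if $t_i$ is bounded, and the second if $t_i\to-\infty$. \qed

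We fix $R$. The next lemma is the only place where Theorem \ref{far} is needed.

\begin{lemma}\label{trap}
For every $\delta_2\in(0,\delta]$ there is $\delta_3(\delta_2)\in(0,\delta_2)$, independent of $\rho$, with the following property. If $u(0)\in\cN_{\delta_3}$ and $|\ep|\le\delta_3$, then the solution of (\ref{mod}) is $\delta$-admissible and stays in $\cN_{\delta_2}$ for as long as $|y(t)|\le\delta_3$.
\end{lemma}
\proof Apply Theorem \ref{far} with a tolerance $\delta_4\ll\delta_2^2$, obtaining $\delta'$ and $R_1$. Take $R_0\ge\max(R_1,4R,\delta_2^{-3})$ so large that $u_*$ is $\delta'/2$-outgoing for $|x|\ge R_0/2$. Let $\beta_0$ be small in terms of these numbers, and let $\delta_3$ be smaller still. Note that $\sup|\cK|=O(\delta_3)$, since $R$ is fixed.

Suppose that $\beta\le\beta_0$ on $[0,t_1]$. Then $|\dot p|\le\delta'$ by (\ref{speed}). The solution is $\delta'$-outgoing where $R_0\le d\le R_0^3$. For $|x-p|\le R_0^3$ this is because $\beta$ is small, and for $t\le R_0^3$ it follows from locally uniform continuous dependence on the data. By Theorem \ref{far}, $u$ is $\delta_4$-outgoing where $d\ge R_0$.

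On a disk of radius $1/\delta_2$ at distance at least $R_0^2$ from $p$, both $u$ and $U_q$ are thus close to wave trains with the same wave vector. A time shift of $U_q$ matches their phases. On the other disks we use $\beta\le\beta_0$, and for $t\le R_0$ we use continuous dependence. Hence $u(t)\in\cN_{\delta_2}$ on $[0,t_1]$. Now (\ref{beta}) gives $\beta\le\beta_0/2$, and the lemma follows by continuity. \qed

\noindent{\bf Proof of Theorem \ref{main}}\hspace{0.2in}
Let $\delta_0=\delta_3(\delta)$. Take $\rho$ so small that, whenever $|y|\le2C_1\rho$ and the data are $U_q+\chi_Ry$, Lemma \ref{ybound} applies, and so does Lemma \ref{trap} with $\delta_2=\delta_0/4$.

\step{Existence.} For $\xi'=(q',y')$, solve (\ref{mod}) with data $U_{q'}+\chi_Ry'$. On the open set of $(s,\xi')$ for which $|y|<2C_1\rho$ on $[0,s]$, put $\Xi_s(\xi')=\xi(u(s))$. This map is continuous, and $\Xi_0$ is the identity.

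Fix $\xi\in\cX_{2\rho}$. By Lemma \ref{ybound} and (\ref{speed}), the solutions of $\Xi_s(\xi')=\xi$ with $s$ in a compact interval form a compact subset of this open set. The degree modulo $2$ is therefore $1$ for every $s$, and a solution exists. We shift the final time to $0$ and let $s\to\infty$. A subsequence converges to an ancient admissible solution in $\cN_{\delta_0/2}$ with $\xi(0)=\xi$. By Lemma \ref{dich}(a), it is the only ancient $\delta$-admissible solution with $\xi(0)=\xi$. We define $\cU(\xi,\ep)$ as its value at time $0$.

\step{Smoothness.} In a bounded chart for $(\xi,\ep)$, let $u_0,u_1,\dots$ be the ancient solutions belonging to equally spaced points with step $h$. Let $\Delta_h^j$ denote the $j$th forward difference, and put $X=|h|w$. We claim that
\[
|\Delta_h^ju|\le CX^j,\qquad1\le j\le M+1 .
\]
This is trivial where $X$ is not small, and for $j=1$ it is Lemma \ref{dich}(a). At times when $X$ is small somewhere, the centers of the $u_i$ are close, so their weights $w$ are comparable.

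Suppose that the claim holds for orders less than $j$. Where $X\le1$, the polynomial interpolating $u_0,\dots,u_{j-1}$ has $i$th derivative $O(X^i)$, and it misses $u_j$ by $\Delta_h^ju=O(X^{j-1})$. The chain rule gives
\[
\Delta_h^jf=f_u(u_0,x,\ep)\Delta_h^ju+O(X^j).
\]
The same argument applies to $\cK\circ\xi$, and to $\xi$ at $t=0$, where it gives $D\xi\,\Delta_h^ju=O(|h|^j)$. Lemma \ref{dich}(b) completes the induction. The mollifications of $\cU$ thus have locally bounded derivatives up to order $M+1$ in $X_{(M+1)\eta}$, so $\cU$ is $C^M$. Then so is
\[
\cF(\xi,\ep)=D\xi(\cU)\big(D\Delta\cU+f(\cU,\cdot,\ep)\big),
\]
because $D\xi$ acts by integration against smooth compactly supported functions.

\step{Invariance and symmetry.} By Lemma \ref{trap}, the ancient solution remains admissible in forward time while $|y|<2\rho$. By uniqueness, it equals $\cU(\xi(t),\ep)$ whenever $|y(t)|<2\rho$, and at those times it solves (\ref{rd}). This proves (i). Uniqueness also gives (iv) and the first part of (v). At $y=0$ and $\ep=0$, the $\xi$-derivatives of the ancient solution solve the linearized equation and are $O(w)$. They lie in $E_q$ by Proposition \ref{spec}, which completes (v).

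\step{Attraction.} A solution $u$ as in (ii) is admissible by Lemma \ref{trap}. Let $u^s$ be the admissible solution on $(-\infty,s]$ with the same coordinates as $u$ at time $s$. Lemma \ref{dich}(a) on $[0,s]$ gives
\begin{equation}\label{attr}
\|u(t)-u^s(t)\|_{\eta,p(t)}\le Ce^{-\nu t}\big(\beta(0)+\beta^s(0)\big),\qquad0\le t\le s .
\end{equation}
Taking $t=s$ proves the first part of (ii), and (iii) follows by sending the initial time to $-\infty$. If $|y|\le\rho$ for all time, a subsequence of $u^s$ converges as $s\to\infty$ to an admissible solution on $\R$ which satisfies the same bound. For large $t$ it has $|y|<2\rho$, so it lies on the manifold and its coordinates solve (\ref{ode}). \qed

\section{Phase-locking}

Let $u_*$ be a meandering spiral with $E_q=\cT_q$. This is Hypothesis 2.2 of \cite{KL}, imposed in a weighted space, where it is compatible with an Archimedean far field. Let $\ep$ be scalar, and put $g=\partial_\ep f(\cdot,\cdot,0)$. By Theorem \ref{main} with $M\ge3$, the dynamics reduce to
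\begin{equation}\label{cb}
\dot q=F_0+\ep F_1(q,\ep).
\end{equation}
If $f$ has the symmetries of a square lattice, then rescaling time so that $\dot\theta$ is constant turns (\ref{cb}) into system (3.1) of \cite{KL}.

Write the spectral projection of $v$ on $\cT_q$ as $\partial_qU_q\cdot\mathcal R_qv$, with $\mathcal R_qv\in\R^4$. The functional $\mathcal R_q$ plays the role of the response functions of \cite{BH,Dierckx}.

\begin{theo}\label{lock}
\begin{enumerate}
\item[(i)] Along every orbit of $F_0$, the functions $F_1(q,0)$ and $\mathcal R_q\,g(U_q,\cdot)$ have the same time average.
\item[(ii)] Let $\omega T/2\pi$ be rational, so that all orbits of $F_0$ have a common minimal period $T'$. The averages in (i) define a vector field $\bar F$ on the three-dimensional manifold of these orbits. Suppose that the orbit of $q_0$ is a linearly stable hyperbolic zero of $\bar F$. Then, for small $\ep>0$, (\ref{rd}) has a time-periodic solution with period $T'+O(\ep)$. Every solution starting in a fixed uniform neighbourhood of $U_{q_0}$, independent of $\ep$, converges exponentially in $X_\eta$ to a time shift of it.
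\end{enumerate}
\end{theo}
\proof Let $q^\ep(t)$ solve (\ref{cb}) with $q^\ep(0)=q$, and differentiate $\cU(q^\ep(t),\ep)$ at $\ep=0$. The result is
\[
V(t)=\partial_qU_{q^0(t)}\int_0^tF_1(q^0(s),0)\,ds+\partial_\ep\cU(q^0(t),0),
\]
and it solves the linearized equation with forcing $g(U_{q^0(t)},\cdot)$. The columns of $\partial_qU_{q^0(t)}$ solve the unforced equation, so $\frac d{dt}\mathcal R_{q^0(t)}V=\mathcal R_{q^0(t)}g$. Since $\mathcal R_q\partial_\ep\cU$ is bounded along the orbit, (i) follows.

By (i), the return map of (\ref{cb}) near the orbit of $q_0$ is ${\rm id}+\ep T'\bar F+O(\ep^2)$ in $C^1$. In a suitable Euclidean norm, it is a contraction of a ball which does not depend on $\ep$. Its fixed point gives the periodic solution, by Theorem \ref{main}(i). In (\ref{attr}) we have $\beta^s(0)\le C\ep$, by (\ref{beta}). A solution which starts uniformly near $U_{q_0}$ is therefore asymptotic to a solution of (\ref{cb}) which starts near $q_0$. This proves (ii). \qed

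\noindent{\bf Interpretation}: The periodic solution is a meandering spiral with a closed tip path, held at a fixed place in the lattice. The hypothesis of (ii) survives the addition of a small detuning term to $g$, so the locking persists in a window of parameters. More generally, by Theorem \ref{main}, every periodic orbit, invariant torus or chaotic set of (\ref{cb}) is realized by Archimedean spirals of (\ref{rd}).

\section{Discussion}

Outward transport does for Archimedean spirals what a spectral gap does for localized ones. The core forgets the far field at an exponential rate. The far field records the whole history of the core, but by Theorem \ref{far} its local wave vector stays close to that of the spiral. The finite-dimensional equations are therefore exact, and not only approximations on a long time scale. The attraction is measured in a weighted norm because disturbances are carried away, and need not decay uniformly.

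Several cases are not covered. The unperturbed spiral must have a bounded tip path. Slowly travelling spirals which bifurcate from it lie on our manifold, but we do not start from a modulated travelling wave of finite speed, as in \cite[\S7]{KL}. A change in the direction of such a wave would cause Doppler shifts which are not small. We also assume that all species diffuse and that the perturbation is homogeneous or periodic, so random media and finite difference grids remain open. Finally, for models such as FitzHugh--Nagumo, Hypotheses \ref{H1} and \ref{H2} must be checked separately.

\appendix
\section{Proofs of Propositions \ref{spec}, \ref{trains} and \ref{green}}

Let $\mathbb T=\R^2/\Gamma\times\R/2\pi\Z$, with Fourier modes $e^{i(\gamma^*\cdot x+j\vt)}$. For $\ep=0$ and $|k|=k_*$, the linearized operator acts on the modes with given $\gamma^*$ as $L(\gamma^*)$. The operator $L(jk)$ is conjugate to $L(0)-ij\Omega_*$. Since $\Omega_*\ne0$, Hypothesis \ref{H1} shows that $0$ is an algebraically simple eigenvalue on $\mathbb T$, even when $k$ is resonant with the lattice.

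\medskip
\noindent{\bf Proof of Proposition \ref{trains}}\hspace{0.2in}
The profile equation is
\[
\hat W=\mathcal A^{-1}\big(\hat W+f(\hat W,x,\ep)\big),\qquad\mathcal A=1-\Omega\partial_\vt-D(\nabla_x+k\partial_\vt)^2 .
\]
The symbol of $\mathcal A$ has size $m=1+|j|+|\gamma^*+jk|^2$, which tends to infinity with $(\gamma^*,j)$. Its first and second derivatives in $(k,\Omega)$ are $O(m^{3/2})$ and $O(m^2)$. So the symbol of $\mathcal A^{-1}$ has bounded second derivatives. Thus $\mathcal A^{-1}$ is compact on the algebra $H^3(\mathbb T)\subset C^1$, and is a $C^1$ function of $(k,\Omega)$ in operator norm.

We append the condition $\cE W(0)=0$. By algebraic simplicity, the derivative with respect to $(\hat W,\Omega)$ is invertible at $(u_\infty,\Omega_*)$, and the implicit function theorem applies. For $\ep=0$, uniqueness shows that $\hat W$ is independent of $x$ and depends only on $|k|$. Differentiating the profile equation in $k$ and the eigenvalue problem in $l$, and pairing both with the adjoint null vector, gives $\nabla\lambda_0(0)=-i\nabla\Omega_0$. \qed

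\noindent{\bf Proof of Proposition \ref{green}}\hspace{0.2in}
We use the Floquet--Bloch transform for the space-time lattice $\Lambda_k$, identifying $\R^3/\Lambda_k$ with $\mathbb T$. On the product of $e^{il\cdot x+\mu t}$ with a periodic function, $\partial_t-L_k$ acts as $\mu-\mathcal L(l)$, where
\[
\mathcal L(l)=\Omega\partial_\vt+D(\nabla_x+k\partial_\vt+il)^2+f_u(\hat W,x,\ep).
\]
By the symbol estimates above, its resolvent is compact, analytic in $l$, and continuous in $(k,\ep)$. For large ${\rm Re}\,\mu$, $G$ is the inverse transform of $(\mu-\mathcal L(l))^{-1}$, integrated over $(l,{\rm Im}\,\mu)$ in the dual torus.

For $\ep=0$ and $|k|=k_*$, Hypothesis \ref{H1} says that the only singular point with real $l$ and ${\rm Re}\,\mu\ge0$ is the origin of this torus. For nearby parameters, the resolvent near the origin is the sum of an analytic function and a simple pole at $\mu=\lambda_0(l)$, where $\lambda_0$ now denotes the perturbed eigenvalue. The residue is given by eigenfunctions $\phi_l$ and adjoint eigenfunctions $\tilde\phi_l$, analytic in $l$, with $\tilde\phi_l\cdot\phi_l$ of mean $1$. By parabolic regularity, they are analytic in $l$ and continuous in $(k,\ep)$ in the uniform norm. We have $\lambda_0(0)=0$ and $\phi_0=W'$, and we put $\tilde W=\tilde\phi_0$.

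For real $a$ with $|a|\le a_0$ small, $\lambda_0(ia)=\bc\cdot a+\psi(a)$ is real, where $\psi$ is uniformly convex and $\psi(a)=O(|a|^2)$. Moreover ${\rm Re}\,\lambda_0(l+ia)\le\lambda_0(ia)-c|l|^2$ for small real $l$. So we may shift the torus of integration to ${\rm Im}\,l=a$ and let ${\rm Re}\,\mu$ decrease to $\lambda_0(ia)$.

Subtract the pole, multiplied by a smooth cutoff. What remains is smooth on the torus, so its inverse transform decays faster than any power, as an operator between the $L^2$ spaces of two cells. In the pole term, removing the cutoff in ${\rm Im}\,\mu$ costs $O(s^{-2})$, and the integral in $\mu$ is then a residue. With a cutoff $\chi_1$ near $l=0$, this gives
\[
e^{a\cdot\zeta-s\psi(a)}G=\int\chi_1(l)\,e^{il\cdot(x-x')+s(\lambda_0(l+ia)-\lambda_0(ia))}\phi_{l+ia}(z)\tilde\phi_{l+ia}(z')^T\frac{dl}{4\pi^2}+O(s^{-2}).
\]
The remainder solves the conjugated equation in $z$ and its adjoint in $z'$, so the bound holds pointwise for large $s$, by interior regularity. For bounded $s\geq1$, (\ref{G}) follows from the Gaussian bound for parabolic systems.

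Let $I(w)=\max_{|a|\le a_0}(a\cdot w-\psi(a))$. It has the stated properties, and the maximizer is $\nabla I(w)$. Take $a=\nabla I(\zeta/s)$. The integral is always $O(1/s)$, which proves (\ref{G}) unless $|\zeta|/s$ is small. In that case $\nabla\psi(a)=\zeta/s$, so the exponent has no linear term in $l$. By Laplace's method the integral equals
\[
(2\pi s)^{-1}(\det\nabla^2\psi(a))^{-1/2}\big(\phi_{ia}(z)\tilde\phi_{ia}(z')^T+O(s^{-1/2})\big).
\]
Since $|a|\le C|\zeta|/s$, this proves (\ref{G}) with $c_0=(2\pi)^{-1}(\det\nabla^2\psi(0))^{-1/2}$. Laplace's method also gives the value of $\int g_s$. \qed

\noindent{\bf Proof of Proposition \ref{spec}}\hspace{0.2in}
Fix $j$, and take data $\|v_i\|_{\eta,0}\le1$ and points $|x_i|\to\infty$ with limiting direction $e$. Translate the corresponding linearized solutions by $x_i$ and divide them by $e^{\eta|x_i|}$. By Hypothesis \ref{H2}, a subsequence converges for $t>0$ to a solution of the equation linearized at a wave train with wave vector $k_*e$. The limit is $O(e^{\eta e\cdot x})$ for $t\le1$. By (\ref{conv}),
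\[
\limsup_{|x|\to\infty}\ \sup_{\|v\|_{\eta,0}\le1}e^{-\eta|x|}|\mathcal P^jv(x)|\le Ce^{-c_g\eta jT/2},
\]
with $C$ independent of $j$. Since $\chi(|x|/R)\mathcal P^j$ is compact for every $R$, the essential spectral radius of $\mathcal P$ is at most $e^{-c_g\eta T/2}$. This proves the first and last assertions. The space $E$ is finite-dimensional and can only shrink as $\eta$ decreases, so it is constant for small $\eta$. \qed

\end{document}
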